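\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{a4wide}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Cubic exponential sums in short intervals of moduli}
\author{Claude}
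\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complete exponential sums attached to any cubic polynomial cancel, with a power saving over the Weil bound, when the modulus runs through any interval $(X,X+H]$ with $X^{5/8+\eps}\leq H\leq X$. This goes below the length $X^{2/3}$ at which Kuznetsov's estimate for Kloosterman sums stops giving cancellation. The proof expresses the mean square of a theta function as a twisted trace over classes of binary cubic forms.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

For a polynomial $f\in\Z[x]$ and an integer $c\geq 1$, the sum
\[
S(f;c)=\sum_{x \bmod c}e\left(\frac{f(x)}{c}\right),\qquad e(z)=e^{2\pi iz},
\]
is called a \emph{complete exponential sum}. If $f$ is cubic, the bounds of Weil and Hua give
\begin{equation}\label{eq trivial}
\sum_{X<c\leq X+H}|S(f;c)|\ll HX^{1/2+\eps}\qquad (X^{1/2}\leq H\leq X).
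\end{equation}
Patterson \cite{patterson1,patterson2} conjectured that there is further cancellation over the modulus, and that $\sum_{c\leq X}S(f;c)\sim k(f)X^{4/3}$. He treated $f=Ax^3$, where $S(f;c)$ reduces to Gauss sums, in \cite{pattersonhua}. General cubic sums behave like Kloosterman sums. They obey a vertical Sato--Tate law \cite{livne}, and modulo primes $p\equiv1\pmod 3$ they are Kloosterman sums with a cubic character \cite{dukeiwaniec}. Livn\'e and Patterson \cite{livnepatterson} used this relation and the spectral theory of metaplectic forms to prove an analogue of the conjecture over the Eisenstein integers, see also Louvel \cite{louvel}. Over $\Z$, the recent preprint \cite{cubicpreprint} gives an asymptotic formula for the smoothly weighted first moment of $S(x^3-3x;c)$.

A finer question is how short an interval of moduli can be if the sums are still to cancel. For the classical Kloosterman sums $S(m,n;c)$, Kuznetsov \cite{kuznetsov} proved that
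\begin{equation}\label{eq kuznetsov}
\sum_{c\leq X}\frac{S(m,n;c)}{c}\ll_{m,n}X^{1/6}(\log X)^{1/3}.
\end{equation}
On an interval of length $H$ this saves a power of $X$ over the Weil bound only if $H\geq X^{2/3+\eps}$. As Sarnak and Tsimerman \cite{sarnaktsimerman} explain, finding cancellation in intervals of length $X^{2/3}$ is the obstacle to lowering the exponent $1/6$. So far only the logarithmic factor in \eqref{eq kuznetsov} has been improved, see \cite{logpreprint}.

Here we show that this obstacle can be overcome for cubic exponential sums. Our main result is the following.

\begin{theorem}\label{theorem sharp}
Let $f\in\Z[x]$ be a cubic polynomial and let $\eps>0$. For $X^{5/8}\leq H\leq X$ we have
\[
\sum_{X<c\leq X+H}S(f;c)\ll_{f,\eps}X^{\eps}\left(X^{13/16}H^{1/2}+X^{23/48}H\right).
\]
\end{theorem}

Comparing with \eqref{eq trivial}, we get a power saving in every interval of length $X^{5/8+\eta}$.

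\begin{corollary}
Let $0<\eta\leq 1/24$. For $X^{5/8+\eta}\leq H\leq X$ we have
\[
\sum_{X<c\leq X+H}S(f;c)\ll_{f,\eps}HX^{1/2-\eta/2+\eps}.
\]
\end{corollary}

\begin{example}
Take $f=x^3+x$ and $H=X^{2/3}$. Then \eqref{eq trivial} gives the bound $X^{7/6+\eps}$, and so would an analogue of \eqref{eq kuznetsov}. Theorem~\ref{theorem sharp} gives
\[
\sum_{X<c\leq X+X^{2/3}}\ \sum_{x\bmod c}e\left(\frac{x^3+x}{c}\right)\ll X^{7/6-1/48+\eps}.
\]
\end{example}

\begin{remark}
\begin{enumerate}
\item To our knowledge, no power saving in intervals of moduli of length $X^{2/3}$ was known for any family of complete sums with a vertical Sato--Tate law.
\item The proof uses the shape of the cubic phase. It does not improve \eqref{eq kuznetsov}, and the problem for classical Kloosterman sums remains open.
\end{enumerate}
\end{remark}

Theorem~\ref{theorem sharp} is deduced from its smooth version.

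\begin{theorem}\label{theorem smooth}
Let $X^{5/8}\ll H\ll X^{2/3}$, and let $w_0$ be a smooth function supported in $[X,X+H]$ with $w_0^{(n)}\ll_n H^{-n}$ for all $n\geq0$. For every cubic polynomial $f\in\Z[x]$ we have
\[
\sum_{c}w_0(c)S(f;c)\ll_{f,\eps}X^{13/16+\eps}H^{1/2}.
\]
\end{theorem}

The proof of Theorem~\ref{theorem smooth} uses no spectral theory. We write the sum as a Fourier coefficient of a periodic function $\Theta(t)$, which collects the terms $e(y^3/c)$ with $|y/c-t|\leq X^{-5/8}$. With $X^{-2/3}$ in place of $X^{-5/8}$, this would be a theta series for $\mathrm{Sp}_4$, restricted by the symmetric cube to a horocycle in $\SL_2$. That restriction was studied by Ginzburg, Rallis and Soudry \cite{grs}, and its relation to cubic sums is due to Mao and Rallis \cite{maorallis}. The wider window is what allows shorter intervals, provided that $\Theta$ still has square root cancellation on average.

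To prove this, we expand $|\Theta|^2$ by the Fourier--Wigner transform (see \cite{folland}), which gives a sum over binary cubic forms. Integrating over $t$ and unfolding turns the contribution of each $\SL_2(\Z)$-class into a sum over the primitive vectors of a plane lattice. As in the Rankin--Selberg method we add the imprimitive vectors, which positivity permits here. The completed sum is oscillatory, and we estimate it by Poisson summation and a count of cubic forms in the manner of Davenport \cite{davenport}.

Section~\ref{section notation} fixes the parameters and recalls the facts on oscillatory integrals that we need. In Section~\ref{section theta} we introduce $\Theta$, expand its square, and remove the major arcs. Forms of discriminant zero are treated in Section~\ref{section degenerate}, and the remaining forms in Section~\ref{section traces}. Theorems~\ref{theorem sharp} and~\ref{theorem smooth} are proved in Section~\ref{section proofs}.

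\section{Notation and oscillatory integrals}\label{section notation}

Throughout Sections~\ref{section notation}--\ref{section traces} we fix an integer $N\geq1$ and a number $0<\eps<10^{-3}$, and we put $M=6N^2$. We let $X$ be large and $X^{5/8}\ll H\ll X^{2/3}$, and we set
\[
T=X/H,\qquad U=X^{3/8},\qquad \delta=U/X=X^{-5/8},\qquad h_0=U\delta=X^{-1/4},\qquad R=X^\eps.
\]
We will often use that
\begin{equation}\label{eq ranges}
X^{1/3}\ll T\ll X^{3/8},\qquad H\delta\ll X^{1/24},\qquad h_0\ll X^{-1/36}H^{-1/3}.
\end{equation}
Implied constants may depend on $N$, on $\eps$, and on the constants in the derivative bounds for the weights. We write $A\lle B$ if $A\ll R^CB$ for an absolute constant $C$. A family of terms is \emph{negligible} if the sum of their absolute values is $O_K(X^{-K})$ for every $K$.

Besides integration by parts we use van der Corput's bound
\begin{equation}\label{eq vdc}
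\int_I g(x)e(\varphi(x))\,dx\ll Y^{-1/2}\left(\|g\|_\infty+\|g'\|_1\right),
\end{equation}
valid if $|\varphi''|\geq Y$ on the interval $I$. We also use the method of stationary phase in the following standard form, which follows from the Morse lemma with parameters (see \cite[Section~7.7]{hormander}).

\begin{lemma}\label{lemma stationary}
Let $g(x,\mathbf u)$ and $\varphi(x,\mathbf u)$ be smooth functions of $x$ in a bounded open interval $I$ and of a parameter $\mathbf u$, with $\varphi$ real. Suppose that $g$ and all derivatives of $g$ and $\varphi$ are $O(1)$, and that $|\partial_x^2\varphi|\gg1$. Suppose that $\varphi(\cdot,\mathbf u)$ has a critical point $x(\mathbf u)$, and that this point and the support of $g(\cdot,\mathbf u)$ lie in a fixed compact subset of $I$. Then for $Y\geq1$ we have
\[
\int g(x,\mathbf u)e(Y\varphi(x,\mathbf u))\,dx=Y^{-1/2}g_1(\mathbf u)\,e\big(Y\varphi(x(\mathbf u),\mathbf u)\big),
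\]
where $g_1$ and each of its derivatives are bounded uniformly in $Y$.
\end{lemma}

\section{A theta function and binary cubic forms}\label{section theta}

Let $w$ be a smooth function supported in $[X,X+H]$ with $w^{(n)}\ll_nH^{-n}$. Fix integers $c_0,y_0$ and a real smooth function $\phi$ supported in $[-1,1]$ with integral $1$. For $t\in\R$ put
\[
\Phi_t(c,y)=w(c)\,\phi\left(\frac{y/c-t}{\delta}\right)e\left(\frac{y^3}{c}\right).
\]
From now on $\ell$ denotes an integer with $1\leq\ell\leq X$ and $(\ell,M)=1$.

\begin{definition}
We define
\[
\Theta_\ell(t)=\ell^2\sum_{\substack{(c,y)\in\ell^3\Z\times\ell\Z\\ (c,y)\equiv(c_0,y_0)\ (N)}}\Phi_t(c,y).
\]
This function has period $M/\ell^2$.
\end{definition}

Our goal is the following bound. The functions $\Theta_\ell$ with $\ell>1$ are auxiliary, and will supply the imprimitive vectors in Section~\ref{section traces}.

\begin{proposition}\label{proposition L1}
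We have $\int_0^M|\Theta_1(t)|\,dt\lle(HU)^{1/2}$.
\end{proposition}

We write a real polynomial of degree at most $3$ as
\[
v(z)=-az^3+3jz^2+hz+k
\]
and call $(a,j,h,k)$ its coordinates. We identify $v$ with the binary cubic form $z_2^3v(z_1/z_2)$, so that $g\in\SL_2(\R)$ acts by $v\mapsto v\circ g$. Put
\[
u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad d(\lambda)=\begin{pmatrix}\lambda&0\\0&1/\lambda\end{pmatrix}.
\]
Then $v_t=v\circ u(t)$ is the polynomial $v(t+z)$, with coordinates $(a,j-at,v'(t),v(t))$. The form $v\circ d(\lambda)$ has coordinates $(\lambda^3a,\lambda j,h/\lambda,k/\lambda^3)$. We define
\[
\cA(v)=\iint\Phi_0\left(c+\tfrac a2,y+\tfrac j2\right)\overline{\Phi_0\left(c-\tfrac a2,y-\tfrac j2\right)}\,e(kc+hy)\,dc\,dy.
\]
With $P_t(c,y)=3y^2t-3cyt^2+c^2t^3$ we have the identities
\begin{equation}\label{eq shear}
\begin{gathered}
\Phi_{t+t'}(c,y)=\Phi_{t'}(c,y-ct)\,e(P_t(c,y)),\\
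P_t\left(c+\tfrac a2,y+\tfrac j2\right)-P_t\left(c-\tfrac a2,y-\tfrac j2\right)+kc+hy=cv(t)+(y-ct)v'(t).
\end{gathered}
\end{equation}
They show that
\begin{equation}\label{eq translate}
\cA(v_t)=\iint\Phi_t\left(c+\tfrac a2,y+\tfrac j2\right)\overline{\Phi_t\left(c-\tfrac a2,y-\tfrac j2\right)}\,e(kc+hy)\,dc\,dy.
\end{equation}
The function $\Phi_0$ is supported in $[X,X+H]\times[-2U,2U]$ and satisfies $\partial_c^m\partial_y^n\Phi_0\ll H^{-m}h_0^n$. Hence $\cA(v)$ vanishes unless $|a|\leq H$ and $|j|\leq4U$, and
\begin{equation}\label{eq decay}
\cA(v)\ll_K HU(1+H|k|)^{-K}(1+|h|/h_0)^{-K}.
\end{equation}

Let $\cL$ be the lattice of those $v$ for which $Nv\in\Z[z]$. It is stable under $\Gamma=\SL_2(\Z)$. For $v\in\cL$ we define the \emph{twisting function}
\[
\chi(v)=\begin{cases}N^{-2}e\left(-k\left(c_0+\frac a2\right)-h\left(y_0+\frac j2\right)\right),&\text{if }a,j\in N\Z,\\0,&\text{otherwise.}\end{cases}
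\]
It depends only on $v$ modulo $M\cL$. Since $\ell$ is invertible modulo $M$, it extends to $\cL\otimes\Z[1/\ell]$, and in particular to the lattice $\cL_\ell=\cL\circ d(\ell)$.

\begin{lemma}\label{lemma square}
We have $|\Theta_\ell(t)|^2=\sum_{v\in\cL_\ell}\chi(v)\cA(v_t)$.
\end{lemma}

\begin{proof}
Open the square and let $(a,j)\in N\ell^3\Z\times N\ell\Z$ be the difference of the two points. Their midpoint runs through $(c_1+\frac a2,y_1+\frac j2)+N\ell^3\Z\times N\ell\Z$, where $(c_1,y_1)$ is any point in the sum defining $\Theta_\ell$. Apply Poisson summation to the midpoint. By \eqref{eq translate}, the frequency $(k,h)\in(N\ell^3)^{-1}\Z\times(N\ell)^{-1}\Z$ contributes $\cA(v_t)$ times
\[
\ell^4\cdot(N^2\ell^4)^{-1}e\left(-k\left(c_1+\tfrac a2\right)-h\left(y_1+\tfrac j2\right)\right)=\chi(v).
\]
For all other $v\in\cL_\ell$ we have $\chi(v)=0$.
\end{proof}

By \eqref{eq decay}, the terms in Lemma~\ref{lemma square} for which $v_t$ lies outside the box
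\[
\cB=\{|a|\leq H,\ |j|\leq4U,\ |h|\leq Rh_0,\ |k|\leq R/H\}
\]
are negligible, uniformly in $t$ and $\ell$. We add or drop such terms freely.

Given $\ell$, we write a rational number as $\rho=p/(\ell^2q)$ with $q\geq1$ and $(p,q)=1$, and we call $r=\ell q$ its \emph{size}. There are $O(r)$ pairs $(\ell,\rho)$ of size $r$ with $\rho$ taken modulo $M/\ell^2$. The elements of $\cL_\ell$ are the polynomials $N^{-1}\ell^{-3}v^*(\ell^2z)$ with $v^*\in\Z[z]$ of degree at most $3$. Those with a multiple root at $\rho$ form a lattice $\cL_{\ell,\rho}$. By Gauss's lemma they correspond to $v^*=(qz-p)^2(\alpha z+\alpha')$ with $\alpha,\alpha'\in\Z$, so they are given by
\begin{equation}\label{eq double root}
v(z)=-a(z-\rho)^3+3b(z-\rho)^2,\qquad -Na=\ell r^2\alpha,\qquad 3Nb=r(\alpha p+\alpha'q).
\end{equation}
Put
\[
r_1=(Hh_0)^{1/2},\qquad\text{so that}\qquad r_1\ll X^{-1/72}H^{1/3}\ll X^{5/24}.
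\]
The set $\mathfrak M_\ell$ of \emph{major arcs} is the union of the intervals $|t-\rho|\leq R\delta$ over all $\rho$ of size $r\leq r_1$. We let $\mathfrak m_\ell$ be its complement in $\R/(M/\ell^2)\Z$.

\begin{lemma}\label{lemma major}
Suppose that $\rho$ has size $r\leq r_1$ and that $|t-\rho|\leq R\delta$. Then every $v\in\cL_\ell$ with $v_t\in\cB$ lies in $\cL_{\ell,\rho}$. Moreover,
\[
\int_{\mathfrak M_1\cap[0,M]}|\Theta_1(t)|\,dt\lle(HU)^{1/2}.
\]
\end{lemma}

\begin{proof}
Taylor expansion at $t$ gives $v(\rho)\ll R^3/H$ and $v'(\rho)\ll R^2h_0$. Since $Nr^3v(\rho)$ is an integer and $r^3\ll HX^{-1/24}$, we have $v(\rho)=0$. Then $qz-p$ divides $v^*$ in $\Z[z]$, so $Nrv'(\rho)$ is an integer. It vanishes because $rh_0\ll X^{-1/24}$.

Now let $\ell=1$. If $v_t\in\cB$, then $|a|\leq H$ and $b\ll U$ in \eqref{eq double root}, which leaves $O(Hq^{-2}(1+Uq^{-2}))$ forms. By Lemma~\ref{lemma square} and \eqref{eq decay} we get $\Theta_1(t)\ll HU/q^2+HU^{1/2}/q$. Therefore the integral is
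\[
\lle\delta\left(HU+HU^{1/2}r_1\right)\ll(HU)^{1/2}.\qedhere
\]
\end{proof}

By Lemma~\ref{lemma major} and the Cauchy--Schwarz inequality, Proposition~\ref{proposition L1} follows from the bound
\begin{equation}\label{eq goal}
\cM:=\sum_\ell\int_{\mathfrak m_\ell}|\Theta_\ell(t)|^2\,dt\lle HU.
\end{equation}
We insert Lemma~\ref{lemma square} and write $\cM=\cM_\infty+\cM_0+\cM_1$. Here $\cM_\infty$ comes from the forms with $a=j=0$, $\cM_0$ from the other forms of discriminant zero, and $\cM_1$ from the forms of non-zero discriminant.

\section{Degenerate forms}\label{section degenerate}

\begin{lemma}\label{lemma diagonal}
We have $\cM_\infty\ll HU$.
\end{lemma}

\begin{proof}
The terms with $a=j=0$ in Lemma~\ref{lemma square} add up to the diagonal $\ell^4\sum|\Phi_t(c,y)|^2$. Integrating over a full period, we get
\[
\cM_\infty\ll U\sum_{\substack{\ell,n\geq1\\X\leq\ell^3n\leq X+H}}\ell.
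\]
The terms with $\ell\leq X^{1/4}$ contribute $O(H+X^{1/2})$ to the last sum. In the other terms $n\ll X^{1/4}$. Each such $n$ occurs with $O(1)$ values of $\ell$, because $T\gg X^{1/3}$. So these terms contribute $\ll\sum_n(X/n)^{1/3}\ll X^{1/2}$.
\end{proof}

To treat $\cM_0$ we need the Fourier transform $\widehat\Phi_\tau(\lambda,\nu)=\iint\Phi_\tau(c,y)e(-\lambda c-\nu y)\,dc\,dy$.

\begin{lemma}\label{lemma fourier}
Let $R\delta\leq|\tau|\leq1$ and put $\omega=1/H+H|\tau|^3$. Then $|\widehat\Phi_\tau(\lambda,\nu)|^2\ll H/(|\tau|\omega)$. Moreover, $\widehat\Phi_\tau(\lambda,\nu)\ll_K(X+|\lambda|+|\nu|)^{-K}$ unless
\begin{equation}\label{eq dual support}
\nu-3X\tau^2\ll U|\tau|+H\tau^2\qquad\text{and}\qquad\left|\lambda+\sgn(\tau)\sqrt{\nu^3/27X}\right|\leq R\omega.
\end{equation}
\end{lemma}

\begin{proof}
For $|\lambda|+|\nu|>X^2$ integration by parts suffices, so we exclude this range. Substitute $y=c(\tau+\delta x)$. The derivative of $y^3/c-\nu y$ in $x$ is $c\delta(3c(\tau+\delta x)^2-\nu)$, and the second derivative has size $U^2|\tau|\geq X^{1/8}$. So the integral over $x$ is negligible unless there is a critical point with $|x|\leq2$. This gives the first condition in \eqref{eq dual support}, which implies $\nu\asymp X\tau^2$. It also confines $c$ to an interval of length $O(U/|\tau|)$.

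Put $H_1=\min(H,U/|\tau|)$. We subtract the value of the phase at $x=0$ and apply Lemma~\ref{lemma stationary} with $Y=U^2|\tau|$ and the parameter $c/H_1$. Up to a negligible error, this gives
\[
\widehat\Phi_\tau(\lambda,\nu)=|\tau|^{-1/2}\int g(c)\,e\left(-2\sgn(\tau)\sqrt{\nu^3c/27}-\lambda c\right)dc.
\]
Here $g^{(n)}\ll H_1^{-n}$, and $g$ is supported in a subinterval of $[X,X+H]$ of length $O(H_1)$. The new phase has second derivative of size $|\tau|^3$. By \eqref{eq vdc} the integral is $\ll\min(H,|\tau|^{-3/2})\ll(H/\omega)^{1/2}$. Finally, $1/H_1\ll\omega$, since $|\tau|/U\leq|\tau|H^{-1/3}\leq\omega$. Integration by parts now gives the second condition in \eqref{eq dual support}.
\end{proof}

\begin{proposition}\label{proposition degenerate}
We have $\cM_0\lle HU$.
\end{proposition}

\begin{proof}
Every form occurring in $\cM_0$ has a unique multiple root $\rho$, which is finite and rational. Unfolding, we get
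\[
\cM_0=\sum_\ell\ \sum_{\rho\bmod M/\ell^2}\ \int_{\R\setminus\mathfrak M_\ell}\ \sum_{0\neq v\in\cL_{\ell,\rho}}\chi(v)\cA(v_t)\,dt.
\]
We write $v$ as in \eqref{eq double root} and put $\tau=t-\rho$.

\emph{Roots of size $r>r_1$.} We use $\cA\ll HU$, so it suffices to show that the measures of the sets $\{t:v_t\in\cB\}$ have sum $\lle1$. The quantity $j^2+ah/3$ is invariant under $v\mapsto v_t$, and it equals $b^2$. So the set is empty unless $|a|\leq H$ and $b\ll U$. Since $v'(t)=3\tau(2b-a\tau)$, its measure is $\lle h_0/|b|$ if $b\neq0$, and $\lle(h_0/|a|)^{1/2}$ if $b=0$.

Put $n=\alpha p+\alpha'q$, so that $|b|\asymp r|n|$. Suppose first that $\alpha n\neq0$. There are $O(H/(\ell r^2))$ values of $\alpha$. Given $\alpha$, the integer $n$ is a multiple of $(\alpha,q)$, and each $n$ occurs for $O((\alpha,q))$ values of $p$ modulo $Mq$. These forms contribute
\[
\lle\sum_{\ell q>r_1}\frac{Hh_0}{\ell r^3}\ll\frac{Hh_0}{r_1^2}=1.
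\]
The forms with $\alpha=0$ contribute $\lle\sum qh_0/(\ell q^2|\alpha'|)\lle h_0$, the sum being over $0<\ell q^2|\alpha'|\ll U$. If $n=0$, then $Na$ is a non-zero multiple of $r^3$. These forms contribute $\lle\sum_{r>r_1}r\cdot(Hh_0)^{1/2}r^{-3}\ll1$.

\emph{Roots of size $r\leq r_1$.} Let $v\neq0$ and $v_t\in\cB$. If $b=0$, then $|a|\gg r^3$ and $|a\tau^3|\leq R/H$. If $b\neq0$, then $|b|\gg r$ and $3b\tau^2=3v(t)-\tau v'(t)\ll R(1/H+h_0|\tau|)$. In both cases
\[
|\tau|\leq\tau_r:=R^2H^{-1/3}r^{-1}.
\]
We restrict the integral to this range and then include the term $v=0$. This costs $\ll HU\sum_{r\leq r_1}r\tau_r\lle HU$. Since $t\notin\mathfrak M_\ell$, we also have $|\tau|>R\delta$.

By \eqref{eq translate} applied to $v_\rho$, the Fourier transform of $\cA(v_t)$ as a function of $(a,b)$ is $|\widehat\Phi_\tau|^2$. We apply Poisson summation on each coset of $M\cL_{\ell,\rho}$. By \eqref{eq double root} this gives
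\begin{equation}\label{eq dual diagonal}
\sum_{v\in\cL_{\ell,\rho}}\chi(v)\cA(v_t)\ll r^{-4}\sum_{\substack{m,n\in\Z\\m\equiv np\ (q)}}\left|\widehat\Phi_\tau\left(\frac{m}{6Nr^3},\frac{n}{2N\ell q^2}\right)\right|^2.
\end{equation}
We split the integral into $O(\log X)$ dyadic ranges $\pm\tau\asymp\theta$ and put $\omega=1/H+H\theta^3$. For given $n$, the first condition in \eqref{eq dual support} confines $\tau$ to a set of measure $O(\delta(1+H\theta/U))$. So by Lemma~\ref{lemma fourier}, each triple $(p,m,n)$ contributes
\begin{equation}\label{eq one triple}
\ll HU\cdot\frac{1+H\theta/U}{r^4X\theta\omega}
\end{equation}
to the integral of \eqref{eq dual diagonal}. It remains to count the triples allowed by \eqref{eq dual support}, for given $\ell$ and $q$.

Let $m\neq0$. Since $r^{-3}\gg X^{1/24}/H$, we have $m\ll r^3X\theta^3$. For given $m$, the integer $n$ lies in an interval of length $\lle r^2\omega/\theta$. It satisfies $(n,q)=(m,q)$, and it occurs for $O((m,q))$ values of $p$. Hence there are $\lle(m,q)+r^2\omega/\theta$ pairs $(n,p)$ for each $m$, and $\lle r^3X\theta^3(1+r^2\omega/\theta)$ triples in all. Using $\omega\geq H^{1/3}\theta^2$ and $\theta\ll\tau_r$, we find that they contribute
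\[
\lle HU\left(1+\frac{H\theta}{U}\right)\left(\frac{\theta^2}{r\omega}+r\theta\right)\lle HU\left(H^{-1/3}+\frac{H^{1/3}}{Ur}\right).
\]
The sum of this over $\ell q\leq r_1$ is $\lle HU$.

Let $m=0$. Then \eqref{eq dual support} forces $X\theta^3\ll R\omega$. Hence $XH\theta^3\ll R$, and in particular $H\theta\ll U$. Now $n$ is a non-zero multiple of $q$ with $n\ll\ell q^2X\theta^2$. So $r\gg(X\theta^2)^{-1}$, and there are $O(r^2X\theta^2)$ pairs $(n,p)$. By \eqref{eq one triple}, the total over all $\ell$ and $q$ is
\[
\ll HU\sum_{\ell q\gg(X\theta^2)^{-1}}\frac{H\theta}{(\ell q)^2}\lle HU\cdot XH\theta^3\lle HU.\qedhere
\]
\end{proof}

\section{Twisted traces of non-degenerate forms - Proof of Proposition~\ref{proposition L1}}\label{section traces}

By Lemma~\ref{lemma diagonal} and Proposition~\ref{proposition degenerate}, the bound \eqref{eq goal} follows once we show that $\cM_1\lle HU$. By Lemma~\ref{lemma major}, the forms of non-zero discriminant are negligible on the major arcs. So in $\cM_1$ we may integrate over the full periods.

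Let $\psi_0$ be a smooth function which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\psi(x)=\psi_0(x/2)-\psi_0(x)$ and $J_0=R^2H^{1/3}$. We split $\cA(v)$ by the partition of unity
\[
1=\psi_0(j/J_0)+\sum_{J=J_0,\,2J_0,\,4J_0,\dots}\psi(j/J),
\]
in which only the terms with $J\leq4U$ matter.

Consider the first piece. If $v_t\in\cB$ has second coordinate $O(J_0)$, then all coordinates of $v_t\circ d(H^{-1/3})$ are $O(R^2)$. For any $g\in\SL_2(\R)$, the number of $F\in\cL$ of non-zero discriminant such that $F\circ g$ has coordinates $O(R^2)$ is $\lle1$. Indeed, by reduction theory we may assume $g=d(\lambda)$ with $\lambda\gg1$. The first two coordinates of $F$ do not both vanish, so $\lambda\ll R^2$, and all coordinates of $F$ are $O(R^8)$. The first piece therefore contributes $\lle HU\sum_\ell\ell^{-2}\ll HU$.

Now fix $J$ with $J_0\leq J\leq4U$, and put
\[
h_1=R(h_0+1/J),\qquad\cA_J(v)=\psi(j/J)\psi_0(h/h_1)\psi_0(Hk/R)\cA(v).
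\]
By \eqref{eq ranges} we have $h_1\ll R^{-1}H^{-1/3}$. The last two cutoffs equal $1$ on $\cB$. So it remains to show that
\begin{equation}\label{eq goal J}
\cM(J):=\sum_\ell\int_0^{M/\ell^2}\sum_{\substack{v\in\cL_\ell\\\operatorname{disc}(v)\neq0}}\chi(v)\cA_J(v_t)\,dt\lle HU.
\end{equation}

\begin{lemma}\label{lemma orbital}
For every real form $v$ of non-zero discriminant we have
\[
\int_\R\cA_J(v_t)\,dt=HU\int_\R W(v_s)\,e\left(Xv(s)+\frac{v''(s)^3}{864X}\right)ds.
\]
Here $W$ is a smooth bounded function of $(a/H,j/J,h/h_1,Hk)$ with bounded derivatives, supported where $|a|\leq H$, $|j|\asymp J$, $h\ll h_1$ and $k\ll R/H$.
\end{lemma}

\begin{proof}
Substitute $y=cs$ in \eqref{eq translate}, and apply \eqref{eq shear} with $s$ in place of $t$. With $j_s=v''(s)/6$ and $x=(t-s)/\delta$ we get
\begin{align*}
\cA(v_t)=\iint&c\,w\left(c+\tfrac a2\right)\overline{w\left(c-\tfrac a2\right)}\,\phi\left(\frac{j_s}{\delta(2c+a)}-x\right)\phi\left(\frac{-j_s}{\delta(2c-a)}-x\right)\\
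&\times e\left(cv(s)+\frac{cj_s^3}{4c^2-a^2}\right)dc\,ds.
\end{align*}
The integrand vanishes unless $|x|\leq1$. The phase is $Xv(s)+j_s^3/4X$, plus $(c-X)v(s)$, plus a function of $(c/H,a/H,j_s/J)$ which is $O(U^3H/X^2)=o(1)$ together with its derivatives. Next, we have
\[
H\delta=o(J),\qquad J\delta+H\delta^2\ll h_1,\qquad h_1\delta+J\delta^2+H\delta^3\ll1/H.
\]
So the cutoffs in $\cA_J(v_t)$ are smooth functions of $x$ and of the scaled coordinates of $v_s$, with bounded derivatives, and they restrict $v_s$ to the stated region. Integrating over $c$ and $t$ gives the factor $XH\delta=HU$.
\end{proof}

For $\Delta\in\R$ let $F_\Delta(\xi,\eta)=\eta(\xi^2+\Delta\eta^2)$, which has discriminant $-4\Delta$. If $\Delta\neq0$, its stabilizer in $\SL_2(\R)$ has order at most $3$. For $\xi\neq0$ put
\[
g(\xi,\eta)=\begin{pmatrix}\xi&0\\\eta&1/\xi\end{pmatrix},\qquad\mu=\xi\eta,\qquad\kappa=\Delta/\xi^3.
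\]
Then $V=F_\Delta\circ g(\xi,\eta)$ is the polynomial
\[
V(z)=\xi z^2(1+\mu z)+\kappa(1+\mu z)^3.
\]
We use the translates $V_\sigma$ to parametrize the support of $W$. Write
\[
\xi=J\xi_1,\qquad\mu=\frac HJ\mu_1,\qquad\sigma=\frac{h_1}J\sigma_1,\qquad\kappa=\frac RH\kappa_1,
\]
and let $\Pi$ be the region $C^{-1}\leq|\xi_1|\leq C$, $|\mu_1|,|\sigma_1|,|\kappa_1|\leq C$, for a large constant $C$. On $\Pi$ the quantities $\mu\sigma$, $\kappa\mu^2/\xi$ and $H\xi\sigma^2$ are $O(R^{-4})$. Hence, with $\vartheta=R/(Jh_1)\in[0,1]$,
\[
\left(\frac{V'''}{6H},\frac{V''(\sigma)}{2J},\frac{V'(\sigma)}{h_1},\frac{HV(\sigma)}{R}\right)=\left(\xi_1\mu_1,\ \xi_1,\ 2\xi_1\sigma_1+3\vartheta\kappa_1\mu_1,\ \kappa_1\right)+o(1),
\]
and the same holds for all derivatives. The map on the right is a diffeomorphism of $\{\xi_1\neq0\}$ onto the set where the second entry is non-zero, uniformly in $\vartheta$. So if $C$ is large enough, every form in the support of $W$ equals $V_\sigma$ for exactly one point of $\Pi$, and this point stays away from the boundary of $\Pi$. We can therefore define a smooth function
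\[
\Xi_\Delta(\xi,\eta)=\int\mathbf 1_\Pi\,W(V_\sigma)\,e\left(XV(\sigma)+\frac{V''(\sigma)^3}{864X}\right)d\sigma.
\]
It vanishes unless
\begin{equation}\label{eq support Xi}
|\xi|\asymp J,\qquad\eta\ll H/J^2,\qquad\Delta\ll RJ^3/H.
\end{equation}

Let $\cC$ be the set of pairs $(\Delta,\Lambda)$, where $\Delta\neq0$ and $\Lambda=g_0\Z^2$ for some $g_0\in\SL_2(\R)$ with $F_\Delta\circ g_0\in\cL$. Each $\Gamma$-class of non-degenerate forms in $\cL$ corresponds to at most three such pairs. The next lemma writes $\cM(J)$ as a twisted trace over $\cC$.

\begin{lemma}\label{lemma unfolding}
There are functions $\chi_{\Delta,\Lambda}$ on $\Lambda/M\Lambda$, bounded by $M$, such that
\[
\cM(J)=HU\sum_{(\Delta,\Lambda)\in\cC}\ \sum_{\mathbf x\in\Lambda}\chi_{\Delta,\Lambda}(\mathbf x)\,\Xi_\Delta(\mathbf x).
\]
\end{lemma}

\begin{proof}
Let $F$ have discriminant $-4\Delta\neq0$, let $g\in\SL_2(\R)$, and put $e_1=(1,0)^t$. We have $F\circ gu(s)=V_\sigma$ if and only if $g(\xi,\eta)u(\sigma)=g_0gu(s)$ for some $g_0$ with $F=F_\Delta\circ g_0$. In that case $(\xi,\eta)^t=g_0ge_1$, and $\sigma-s$ does not depend on $s$. So Lemma~\ref{lemma orbital} gives
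\[
\int_\R\cA_J(F\circ gu(t))\,dt=HU\sum_{g_0:\,F=F_\Delta\circ g_0}\Xi_\Delta(g_0ge_1).
\]
In \eqref{eq goal J} we write $v=F\circ d(\ell)$ with $F\in\cL$, and unfold using $d(\ell)u(M/\ell^2)=u(M)d(\ell)$. Choosing one $g_0$ for each element of $\cC$, we obtain
\[
\cM(J)=HU\sum_{(\Delta,\Lambda)\in\cC}\ \sum_\ell\ \sum_{\gamma\in\Gamma/\langle u(M)\rangle}\chi(F_\Delta\circ g_0\gamma d(\ell))\,\Xi_\Delta(\ell g_0\gamma e_1).
\]
The condition $\ell\leq X$ can be dropped. Indeed, for larger $\ell$ no translate of a non-degenerate form in $\cL_\ell$ has $|a|\leq H$ and $|j|\leq4U$. Then $\mathbf n=\ell\gamma e_1$ runs through all vectors of $\Z^2$ which are primitive modulo $M$. Each occurs for $M$ classes $\gamma$. The corresponding matrices $\gamma d(\ell)$ reduce to the $M$ elements of $\SL_2(\Z/M\Z)$ with first column $\mathbf n$. Hence we can take
\[
\chi_{\Delta,\Lambda}(g_0\mathbf n)=\sum_{\substack{g\in\SL_2(\Z/M\Z)\\ge_1\equiv\mathbf n\ (M)}}\chi\big((F_\Delta\circ g_0)\circ g\big).\qedhere
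\]
\end{proof}

We will apply Poisson summation on $\Lambda$, with the transform
\[
\widehat\Xi_\Delta(\xi^*,\eta^*)=\iint\Xi_\Delta(\xi,\eta)e(\xi\eta^*-\eta\xi^*)\,d\xi\,d\eta.
\]
A lattice of covolume $1$ is its own dual under this pairing.

\begin{lemma}\label{lemma Xi hat}
Put $Z=X|\Delta|/J^3$, so that $Z\ll RT$ by \eqref{eq support Xi}. Then
\[
\widehat\Xi_\Delta\lle\frac{H}{J\sqrt{XJ}}\cdot\begin{cases}Z^{-1/2},&\text{if }Z\geq X^{1/7},\\1,&\text{otherwise.}\end{cases}
\]
Moreover, with $\xi_0=R^3(T/J+J^2/H)$ and $\eta_0=R^3T/J$, we have
\[
\widehat\Xi_\Delta(\xi^*,\eta^*)\ll_KX\left(1+R|\xi^*|/\xi_0+R|\eta^*|/\eta_0\right)^{-K}.
\]
\end{lemma}

\begin{proof}
On $\Pi$ we have $V''(\sigma)/2-\xi\ll Hh_1/J$. So $V''(\sigma)^3/864X-\xi^3/108X$ and its derivatives in the scaled variables are $O(JHh_1/X)=o(1)$, and we absorb this difference into the amplitude. With $Y=Xh_1^2/J\geq1$ we have
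\[
XV(\sigma)=X\kappa+Y\left(\xi_1\sigma_1^2+3\vartheta\kappa_1\mu_1\sigma_1+o(1)\right),
\]
again together with all derivatives. Each derivative of $W(V_\sigma)$ in $\sigma_1$ costs $O(1)$, and each derivative in another scaled variable costs $O(R)$. So Lemma~\ref{lemma stationary} applies to the integral over $\sigma_1$, with the parameter $(R\xi/J,R\eta J^2/H)$.

To find the critical value, put $\lambda=\kappa\mu^2/\xi=\Delta\eta^2/\xi^2$, which is $O(RH/J^3)=o(1)$. Then $V(x/\mu)=\xi\mu^{-2}(x^2(1+x)+\lambda(1+x)^3)$. So the critical value of $V$ near $0$ is $\kappa\Upsilon(\lambda)$, for a fixed function $\Upsilon$ which is analytic near $0$ and has $\Upsilon(0)=1$. We obtain
\[
\Xi_\Delta(\xi,\eta)=\frac{G(\xi,\eta)}{\sqrt{XJ}}\,e(\varphi(\xi,\eta)),\qquad\varphi(\xi,\eta)=\frac{X\Delta}{\xi^3}\,\Upsilon\left(\frac{\Delta\eta^2}{\xi^2}\right)+\frac{\xi^3}{108X},
\]
where $G$ is supported in \eqref{eq support Xi} and $\partial_\xi^m\partial_\eta^nG\ll(R/J)^m(RJ^2/H)^n$.

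The support has area $O(H/J)$. If $Z\geq X^{1/7}$, then $|\partial_\xi^2\varphi|\asymp Z/J^2$, because $J^3/X\ll X^{1/8}$. So the first bound follows from \eqref{eq vdc}. For $n\geq1$ we have
\[
\partial_\xi^n\varphi\ll RTJ^{-n},\qquad\partial_\eta^n\varphi\ll R^2XJ^{-3}(J^2/H)^n.
\]
Hence each derivative of $\Xi_\Delta$ costs $O(\eta_0/R)$ in $\xi$ and $O(\xi_0/R)$ in $\eta$. This gives the second bound.
\end{proof}

It remains to count the dual vectors on average over the classes. Note that $|\Delta|\gg1$ for all $(\Delta,\Lambda)\in\cC$.

\begin{lemma}\label{lemma counting}
Let $\Delta_1\gg1$ and $\xi_2,\eta_2>0$, and put $\mathcal K=[-\xi_2,\xi_2]\times[-\eta_2,\eta_2]$. Then
\[
\sum_{\substack{(\Delta,\Lambda)\in\cC\\\Delta_1\leq|\Delta|<2\Delta_1}}\#(\Lambda\cap\mathcal K)\ll\Delta_1\left(1+\xi_2\eta_2+\xi_2+\Delta_1^{1/4}\eta_2\right).
\]
\end{lemma}

\begin{proof}
Let $m(\Lambda)$ be the first minimum of $\Lambda$ with respect to $\mathcal K$. By Minkowski's second theorem, $\#(\Lambda\cap\mathcal K)\ll1+\xi_2\eta_2+1/m(\Lambda)$.

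We use the Euclidean norm $\|(\xi,\eta)\|^2=\Delta_1^{-1/2}\xi^2+\Delta_1^{1/2}\eta^2$, for which $\Lambda$ still has covolume $1$. In an orthonormal basis $F_\Delta$ has coefficients $O(\Delta_1^{1/4})$. The points of $\mathcal K$ have norm $O(E)$, where $E=\xi_2+\Delta_1^{1/4}\eta_2$.

We sort the lattices by the length $\asymp1/\lambda$ of a shortest vector $\mathbf x_1$, where $\lambda\gg1$ is a power of $2$. Such a lattice has $\gg\lambda^2$ positively oriented bases $(\mathbf x_1,\mathbf x_2)$ with $\|\mathbf x_2\|\ll\lambda$. In each of them $F_\Delta$ becomes a form $\sum_{i=0}^3a_iz_1^{3-i}z_2^i$ with
\[
a_i\in N^{-1}\Z,\qquad a_i\ll\Delta_1^{1/4}\lambda^{2i-3}.
\]
A given form arises from at most three choices of $\Delta$, $\Lambda$ and the basis.

There are $O(\Delta_1)$ such forms with $a_0\neq0$. So there are $O(\Delta_1/\lambda^2)$ pairs $(\Delta,\Lambda)$ with $F_\Delta(\mathbf x_1)\neq0$. They satisfy $1/m(\Lambda)\ll\lambda E$, and summing over $\lambda$ gives the stated bound for them.

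If $a_0=0$, then $a_1\neq0$ and $\lambda\ll\Delta_1^{1/4}$. There are $O(\Delta_1^{3/4}\lambda)$ such pairs for each $\lambda$, hence $O(\Delta_1)$ in all. Write $\mathbf x_1=(\xi,\eta)$. The covariance of the Hessian gives $a_1^2=\xi^2-3\Delta\eta^2$, which is $\xi^2$ or $4\xi^2$ because $F_\Delta(\mathbf x_1)=0$. So $|\xi|\gg1$. The lattice vectors which are not multiples of $\mathbf x_1$ have norm $\gg1$. Together these facts give $1/m(\Lambda)\ll E$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition L1}]
We have to prove \eqref{eq goal J}. By Lemma~\ref{lemma unfolding} and Poisson summation on the cosets of $M\Lambda$,
\[
\cM(J)\ll HU\sum_{(\Delta,\Lambda)\in\cC}\ \sum_{\mathbf x\in M^{-1}\Lambda}|\widehat\Xi_\Delta(\mathbf x)|.
\]
The vectors outside $[-\xi_0,\xi_0]\times[-\eta_0,\eta_0]$ are negligible, by the second bound of Lemma~\ref{lemma Xi hat} and by Lemma~\ref{lemma counting} applied to dilates of this box. For the others we split into dyadic ranges $|\Delta|\asymp\Delta_1=ZJ^3/X$. Since $Z\ll RT$ and $X^{1/7}\leq T^{1/2}$, the first bound of Lemma~\ref{lemma Xi hat} gives in both of its cases
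\[
\Delta_1|\widehat\Xi_\Delta|\lle\frac{H}{J\sqrt{XJ}}\cdot\frac{T^{1/2}J^3}{X}=\left(\frac{J^3}{XT}\right)^{1/2}.
\]
We apply Lemma~\ref{lemma counting} with $(\xi_2,\eta_2)=(M\xi_0,M\eta_0)$, and use $\Delta_1\lle J^3/H$ and $T/J\leq1+T^2/J^2$. This yields
\begin{align*}
\frac{\cM(J)}{HU}&\lle\left(\frac{J^3}{XT}\right)^{1/2}\left(1+\frac{T^2}{J^2}+\frac{TJ}{H}+\frac{J^2}{H}+\frac{T}{(JH)^{1/4}}\right)\\
&=\left(\frac{J^3}{XT}\right)^{1/2}+\left(\frac{T^3}{XJ}\right)^{1/2}+\left(\frac{J^5T^3}{X^3}\right)^{1/2}+\left(\frac{J^7T}{X^3}\right)^{1/2}+\left(\frac{J^5T^3}{X^3}\right)^{1/4}.
\end{align*}
Since $X^{5/24}\ll J\ll X^{3/8}$ and $X^{1/3}\ll T\ll X^{3/8}$, each of the five terms is $O(1)$. This proves \eqref{eq goal J}, hence \eqref{eq goal} and the proposition.
\end{proof}

\section{Sums over short intervals - Proof of Theorems~\ref{theorem sharp} and~\ref{theorem smooth}}\label{section proofs}

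\begin{proof}[Proof of Theorem~\ref{theorem smooth}]
Write $f(x)=Ax^3+Bx^2+Cx+D$. Replacing $x$ by $-x$ if necessary, we may assume $A>0$. With $N=27A^2$ and $y=3Ax+B$ we have
\[
Nf(x)=y^3+\beta y+\beta_0
\]
for integers $\beta,\beta_0$ depending only on $f$. We apply the results above with $NX$ and $NH$ in place of $X$ and $H$, with $c_0=0$, and with $w(c)=w_0(c/N)e(\beta_0/c)$. Unfolding gives
\[
\int_0^M\Theta_1(t)e(\beta t)\,dt=\delta\,\widehat\phi(\beta\delta)\sum_{c\equiv0\ (N)}w(c)\sum_{\substack{y\bmod Mc\\y\equiv y_0\ (N)}}e\left(\frac{y^3+\beta y}{c}\right).
\]
We sum this over the $9A$ classes $y_0$ modulo $N$ with $y_0\equiv B\pmod{3A}$. For $c=Nn$, the variable $x$ then runs through the residues modulo $9AMn$. So the right-hand side becomes
\[
9AM\,\delta\,\widehat\phi(\beta\delta)\sum_nw_0(n)S(f;n).
\]
We have $\widehat\phi(\beta\delta)=1+o(1)$. Proposition~\ref{proposition L1} now gives
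\[
\sum_nw_0(n)S(f;n)\lle\delta^{-1}(HU)^{1/2}\ll X^{13/16}H^{1/2}.
\]
Since $\eps$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem sharp}]
We first verify \eqref{eq trivial}. Let $p\nmid3A$ be a prime and let $u$ be coprime to $p$. Then $|S(uf;p)|\leq2\sqrt p$ by Weil \cite{weil}, and $|S(uf;p^2)|\leq2p$ because $f'$ has at most two roots modulo $p$. Hua's bound \cite[Theorem~7.1]{vaughan} gives $S(uf;q)\ll_{f,\eps}q^{2/3+\eps}$ for $(u,q)=1$. By the Chinese remainder theorem, $S(f;c)\ll c^{1/2+\eps}c_3^{1/6}$, where $c_3$ is the cube-full part of $c$. There are $O(Y^{1/3})$ cube-full numbers up to $Y$, so
\[
\sum_{X<c\leq X+H}c_3^{1/6}\leq\sum_{\substack{n\leq2X\\n\text{ cube-full}}}n^{1/6}\left(\frac Hn+1\right)\ll H+X^{1/2}.
\]
This proves \eqref{eq trivial}.

Now let $X^{5/8}\leq H\ll X^{2/3}$. We decompose the indicator function of $(X,X+H]$ smoothly and dyadically, according to the distance from the endpoints. This gives $O(\log X)$ weights as in Theorem~\ref{theorem smooth}, with lengths between $X^{5/8}$ and $H$ up to constants. What remains is a bounded function supported within $O(X^{5/8})$ of the endpoints. By Theorem~\ref{theorem smooth} and \eqref{eq trivial},
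\[
\sum_{X<c\leq X+H}S(f;c)\ll X^{13/16+\eps}H^{1/2}+X^{9/8+\eps}\ll X^{13/16+\eps}H^{1/2}.
\]
If $X^{2/3}\leq H\leq X$, we cut the interval into $O(HX^{-2/3})$ intervals of length $\asymp X^{2/3}$ and apply this bound to each of them. The result is $O(HX^{23/48+\eps})$, which completes the proof.
\end{proof}

\end{document}
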